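\documentclass{article}
\usepackage[letterpaper, margin=1.0in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb{E}}
\title{12-Approximation for Metric Violation Distance\\ and Its Chromatic Extension via Deficit LP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Metric Violation Distance (MVD) asks for the smallest number of entries of a distance matrix that must be changed to obtain a metric. It contains Correlation Clustering and Ultrametric Violation Distance, and its chromatic extension also contains Chromatic Correlation Clustering. These three problems have constant-factor approximations, whereas the best known factor for MVD has been $O(\log n)$.

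We give a deterministic $12$-approximation algorithm for MVD and for its chromatic extension. The algorithm discards a maximal packing of violated triangles, solves one linear program, and discards the support of the solution. The analysis bounds this support through a dual solution of maximum entropy. The same method gives a factor of $8.54$ when distances may only increase, and shows that a matrix at Hamming distance $k$ from the set of metrics contains $\Omega(k)$ edge-disjoint violated triangles.
\end{abstract}

\section{Introduction}

\textbf{Correlation Clustering (CC)} takes a complete graph whose edges are marked similar or dissimilar, and asks for a partition that contradicts as few marks as possible~\cite{BBC04}. In \textbf{Chromatic Correlation Clustering (CCC)}~\cite{BGGTU15}, a pair carries either a color from a set $L$ or the dissimilarity mark $\gamma$. Every cluster receives a color, and a colored pair is satisfied only inside a cluster of its own color. Lee, Fan and Lee~\cite{LFL25} view CCC as the task of repairing a function on pairs so that it obeys a condition on triangles. They compare it with \textbf{Ultrametric Violation Distance (UMVD)}, in which the repaired function must be an ultrametric.

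The most basic condition on triangles is the triangle inequality itself. In \textbf{Metric Violation Distance (MVD)}~\cite{FRV18,GJ17}, the input is a set $V$ of $n$ points with positive rational values $w(uv)$ on all pairs. The goal is a metric $\rho$ on $V$ that minimizes
\[
\text{cost}(\rho)=\Big|\Big\{uv\in\tbinom V2 : \rho(uv)\ne w(uv)\Big\}\Big|.
\]
Cohen-Addad, Fan, Lee and de Mesmay~\cite{CFLM22} obtained a constant factor for UMVD and a factor of $O(\log n)$ for MVD. To our knowledge, the latter has not been improved, and it has remained open whether MVD admits any constant factor.

We work with a problem that contains all four. In \textbf{Chromatic MVD}, each pair also has a label $\phi(uv)\in L\cup\{\gamma\}$, and a solution consists of a metric $\rho$ and a coloring $\Phi:V\to L$. A pair $uv$ is \emph{violated} if $\rho(uv)\ne w(uv)$, or if $\phi(uv)\in L$ and at least one of $\Phi(u),\Phi(v)$ differs from $\phi(uv)$. The cost is the number of violated pairs, and $\opt$ denotes its minimum. MVD is the case $\phi\equiv\gamma$. The reductions from CC, CCC and UMVD are in Section~\ref{sec:hitting}.

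The obstacles to a metric are cycles. For a path $P$ with ends $s$ and $t$, let $|P|$ be its number of edges and $w(P)$ their total weight. Define the \emph{top} and the \emph{deficit} of $P$ by
\[
\tau(P)=st,\qquad \df(P)=w(st)-w(P).
\]
The path is \emph{broken} if $\df(P)>0$. In that case $P$ and its top form a \emph{broken cycle}, whose \emph{light} edges are the edges of $P$. Broken triangles are easy to handle greedily. The difficulty is that discarding them can leave broken cycles of every greater length.

\subsection{Our Contributions}

\begin{theorem}[Main result]\label{thm:main}
Chromatic MVD, and in particular MVD, has a deterministic polynomial-time approximation algorithm with ratio $\frac72(2+\sqrt2)<11.95$.
\end{theorem}

MVD is at least as hard to approximate as Vertex Cover~\cite{FRV18}. Under the Unique Games Conjecture~\cite{KR08}, its best possible ratio therefore lies between $2$ and $12$. The ratio in Theorem~\ref{thm:main} does not improve on the specialized algorithms for CC, CCC and UMVD. The advance is for general metrics, where the ratio drops from logarithmic to constant.

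The method has two further consequences. The first concerns \emph{increase-only} MVD, where $\rho\ge w$ is required. The best earlier ratio we know for this variant is $O(\opt^{1/3})$~\cite{FRV18}.

\begin{theorem}\label{thm:increase}
Increase-only MVD has a deterministic polynomial-time approximation algorithm with ratio $\frac52(2+\sqrt2)<8.54$.
\end{theorem}

The second says that triangles alone determine the distance to a metric, up to a constant factor.

\begin{theorem}\label{thm:triangles}
There is an absolute constant $K$ such that, in every MVD instance, every maximal family of edge-disjoint broken triangles has at least $\opt/K$ members.
\end{theorem}

In particular, the LP that covers only the broken triangles has value $\Omega(\opt)$.

\subsection{Overview of Techniques}

\paragraph{Covering the deficit.}
Let $D$ be a set of $O(\opt)$ pairs that meets every broken triangle, and remove it. We then solve an LP in which each remaining broken cycle must be covered by an amount equal to its deficit. This is an $\ell_1$ objective, and its value may be unrelated to $\opt$. We use only the support of the solution. The dual is a fractional packing of broken cycles, and it saturates every edge of that support. The total weight of the packing is at most $\opt$, so it suffices to show that its cycles are short on average, apart from a term proportional to $|D|$.

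\paragraph{Shortcuts and exchanges.}
With the deficit as the demand, the packed paths are shortest paths for one common length function. Two packed paths that share two vertices can therefore exchange the segments between them without affecting feasibility or optimality. We choose an optimal packing of minimum total load and, subject to that, of maximum entropy. Minimum load forces every chord that skips one vertex of a packed path to be saturated or to lie in $D$. Maximum entropy makes a segment independent of the rest of its path, given the two ends of the segment.

\paragraph{Counting chords.}
Suppose that the paths have common ends and that every vertex has $\Delta$ possible successors. From a vertex $b$ there are then $\Delta^2$ continuations $b,c,d$. The unordered pair $\{c,d\}$ determines the continuation, because $c$ is closer to $b$ than $d$ is. Hence at least $\sqrt2\,\Delta$ vertices are within two steps of $b$. So edges and chords together outnumber the edges by a factor of $\sqrt2$, and the surplus must come from $D$. Section~\ref{sec:chord} proves such an inequality for arbitrary ends and degrees. The loss is only a constant per path.

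\subsection{Related Work}

MVD was introduced by Fan, Raichel and Van Buskirk~\cite{FRV18} and by Gilbert and Jain~\cite{GJ17}. The former paper characterizes solutions through broken cycles. Its $O(\opt^{1/3})$-approximation first covers short broken cycles and then exploits the chords of the longer ones, and we follow that general plan. The latter paper proposes $\ell_1$ relaxations as heuristics; minimizing an $\ell_p$ error is the metric nearness problem~\cite{BDST08}. The $O(\log n)$-approximation of~\cite{CFLM22} is a pivot algorithm. Completeness of the input matters, since on arbitrary graphs the problem is at least as hard as Multicut~\cite{FGRSV20}.

For UMVD, Charikar and Gao~\cite{CG24} obtained a factor of $5$. For CC, the cluster LP of Cao et al.~\cite{CCLLNV24} led to a factor of $1.387$~\cite{GS26}. Its chromatic version gives a factor of $1.64$ for CCC~\cite{LFL25}. Our algorithm does not use the cluster LP.

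Two tools in our analysis are familiar from other settings. Exchanging segments of shortest paths is standard in work on distance preservers~\cite{CE06}, and averaging logarithms over a random walk is a standard way of counting in irregular graphs~\cite{AHL02}. Apart from LP duality and elementary properties of entropy, the proofs below are self-contained.

\section{Overview of the Framework}

\subsection{Deficit LP}\label{sec:lp}

Fix $D\subseteq\binom V2$, and let $G=(V,E)$ with $E=\binom V2\setminus D$. Let $\mathcal P$ be the set of undirected paths of $G$ that have at least one edge and whose top belongs to $E$. We consider the following LP.
\begin{align}
\text{minimize}\quad&\sum_{e\in E}x_e \tag{deficit LP}\label{eq:primal}\\
\text{subject to}\quad&x_{\tau(P)}+\sum_{e\in P}x_e\ge \df(P)&&\forall P\in\mathcal P\notag\\
&x_e\ge0&&\forall e\in E\notag
\end{align}
It is feasible and bounded. Put $\lambda=w+x$. The constraints say exactly that $\dist_\lambda(s,t)\ge w(st)-x_{st}$ for every $st\in E$, where $\dist_\lambda$ is the shortest-path distance in $G$. This holds if and only if there are numbers $y_{s,v}$ with
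\[
y_{s,s}=0,\qquad y_{s,v}\le y_{s,u}+w(uv)+x_{uv}\quad(uv\in E),\qquad y_{s,t}\ge w(st)-x_{st}\quad(st\in E).
\]
Thus the LP has a formulation with $O(n^2)$ variables and $O(n^3)$ constraints, and it can be solved in polynomial time.

The dual is needed only for the analysis.
\begin{align}
\text{maximize}\quad&\sum_{P\in\mathcal P}\df(P)\,\mu(P)\tag{packing LP}\label{eq:dual}\\
\text{subject to}\quad&\load(e):=\sum_{P\ni e}\mu(P)+\sum_{P:\,\tau(P)=e}\mu(P)\le1&&\forall e\in E\notag\\
&\mu(P)\ge0&&\forall P\in\mathcal P\notag
\end{align}
A path $P$ is \emph{packed} if $\mu(P)>0$. If $a,b,c$ are consecutive vertices of a packed path, we call the pair $ac$ a \emph{chord}. We give both orientations of $P$ the weight $\mu(P)$, give all other walks weight zero, and write concatenation of walks as juxtaposition.

\begin{theorem}\label{thm:packing}
Suppose that $G$ has no broken triangle. Let $x$ be an optimal solution of \eqref{eq:primal}, and let $\lambda=w+x$. Then \eqref{eq:dual} has an optimal solution $\mu$ with the following properties.
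\begin{itemize}
\item[\textup{(P1)}] Every packed path is broken, has at least three edges, and is a $\lambda$-shortest path in $G$.
\item[\textup{(P2)}] Every chord either belongs to $D$ or has load $1$.
\item[\textup{(P3)}] Let $u\ne v$. For all walks $A,A'$ ending at $u$, all walks $I,I'$ from $u$ to $v$, and all walks $B,B'$ starting at $v$,
\[
\mu(AIB)\,\mu(A'I'B')=\mu(AI'B)\,\mu(A'IB').
\]
Here $A,A',B,B'$ may consist of a single vertex.
\end{itemize}
\end{theorem}

We prove this theorem in Section~\ref{sec:construction}.

\subsection{Algorithmic Framework}

A \emph{conflict} consists of two pairs that share a vertex and carry different colors from $L$. Plain MVD has no conflicts.

\begin{algorithm}[H]
\caption{Triangle Packing and Deficit LP}\label{alg:main}
\begin{algorithmic}
\State \textbf{Input:} Distances $w$ and labels $\phi$
\State \textbf{Output:} A metric $\rho$ and a coloring $\Phi$
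\State $D\gets\emptyset$
\While{some broken triangle or conflict has none of its pairs in $D$}
\State Add its pairs to $D$
\EndWhile
\State Compute any optimal solution $x$ of \eqref{eq:primal} on $E=\binom V2\setminus D$
\State $S\gets D\cup\supp(x)$
\State \Return the solution obtained from $S$ by Proposition~\ref{prop:hit}
\end{algorithmic}
\end{algorithm}

The set $S$ meets every conflict. It also meets every broken cycle: a broken cycle that avoids $D$ has positive deficit, so the LP puts a positive value on one of its edges. The next subsection shows that this is all we need for feasibility.

\subsection{Repair as a Hitting Set}\label{sec:hitting}

For plain MVD, the following characterization is from~\cite{FRV18}.

\begin{proposition}\label{prop:hit}
The violated pairs of any solution meet every broken cycle and every conflict. Conversely, given a set $S$ that meets all of them, one can compute in polynomial time a solution that violates only pairs of $S$.
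\end{proposition}
\begin{proof}
A metric cannot agree with $w$ on an entire broken cycle, and a vertex cannot have two colors. This proves the first statement.

For the converse, let $\rho(uv)$ be the minimum of $\max_e w(e)$ and the $w$-distance between $u$ and $v$ in the graph $(V,\binom V2\setminus S)$. This is a metric. Since that graph has no broken cycle, $\rho=w$ outside $S$. At each vertex, the colored pairs outside $S$ all have the same color. Assign that color to the vertex, or any color if there is no such pair.
\end{proof}

\begin{proposition}
CC and UMVD are special cases of MVD, and CCC is a special case of Chromatic MVD.
\end{proposition}
\begin{proof}
For CCC, put $w=1$ on colored pairs and $w=n$ on pairs labeled $\gamma$. A broken cycle is then a path of colored pairs closed by a $\gamma$-pair. A set of pairs can be satisfied by one chromatic clustering if and only if it contains no such cycle and no conflict; the clusters are the components of its colored pairs. CC is the case of one color, in which there are no conflicts and the labels can be dropped.

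For UMVD, replace the $i$-th smallest input value by $n^i$. A cycle is then broken if and only if it has a unique longest edge. A set of pairs extends to an ultrametric if and only if it contains no such cycle, as one sees by taking bottleneck distances. In each case Proposition~\ref{prop:hit} shows that the feasible sets of discarded pairs coincide.
\end{proof}

\section{Chord Analysis}\label{sec:chord}

The following lemma is the core of the proof. It concerns weighted families of shortest paths and does not refer to the LP.

\begin{lemma}[Chord inequality]\label{lem:chord}
Let $G$ be a graph on $V$ with positive edge lengths $\lambda$. Let $\mu$ be a nonnegative weighting of shortest paths, each with at least three edges, that satisfies \textup{(P3)}. Suppose that $m(e):=\sum_{P\ni e}\mu(P)\le1$ for every edge $e$. Let $\kappa:\binom V2\to\mathbb R_{\ge0}$ satisfy $\kappa(e)\ge m(e)$ on every edge and $\kappa(ac)\ge1$ on every chord. Then
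\[
\sum_{e\in\binom V2}\kappa(e)\ \ge\ \sqrt2\,\Big(\Lambda-\frac52f\Big),
\qquad\text{where}\quad \Lambda=\sum_P|P|\,\mu(P),\quad f=\sum_P\mu(P).
\]
\end{lemma}

The sums defining $m(e)$, $\Lambda$ and $f$ range over undirected paths. In the proof we use both orientations of each path. For an ordered pair $Z=(s,t)$, let $m_Z(v_0,\dots,v_j)$ be the total weight of the oriented paths from $s$ to $t$ on which $v_0,\dots,v_j$ occur consecutively and in this order. Let $m(v_0,\dots,v_j)=\sum_Zm_Z(v_0,\dots,v_j)$. Exactly one orientation of a path through the edge $uv$ traverses it from $u$ to $v$, so $m(u,v)=m(uv)\le1$.

\begin{lemma}\label{lem:product}
Under the hypotheses of Lemma~\ref{lem:chord}, the following hold.
\begin{enumerate}
\item[\textup{(a)}] If $c$ is not an end of $Z$, then $m_Z(b,c,d)\,m_Z(c)=m_Z(b,c)\,m_Z(c,d)$.
\item[\textup{(b)}] If $u$ precedes $v$ on some oriented packed path, then there is a probability distribution $\pi_{uv}$ on the ordered pairs $Z$ such that $m_Z(I)=m(I)\,\pi_{uv}(Z)$ for every path $I$ from $u$ to $v$.
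\end{enumerate}
\end{lemma}
\begin{proof}
Fix $u\ne v$. Consider the matrix with rows indexed by the paths $I$ from $u$ to $v$, columns indexed by the pairs of paths $(A,B)$, and entries $\mu(AIB)$. By (P3), all its $2\times2$ minors vanish. Hence $\mu(AIB)=\alpha(I)\beta(A,B)$ for nonnegative functions $\alpha$ and $\beta$.

The pair $Z$ of ends depends only on $(A,B)$. Part (b) follows by taking $\pi_{uv}(Z)$ proportional to the sum of $\beta(A,B)$ over the columns with ends $Z$.

For (a), write $Z=(s,t)$ and take $(u,v)=(s,c)$. The weight of a path from $s$ to $t$ through $c$ is a function of its part before $c$ times a function of its part after $c$. Under these weights, the predecessor and the successor of $c$ are therefore independent, which is the stated identity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chord}]
We may assume $\mu\neq0$. Set $\pi_{uv}\equiv0$ for the ordered pairs not covered by Lemma~\ref{lem:product}(b). For $u\ne v$, define
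\[
g_Z(u,v)=\kappa(uv)\,\pi_{uv}(Z),\qquad
g_Z^{+}(u)=\sum_{v\ne u}g_Z(u,v),\qquad
g_Z^{-}(v)=\sum_{u\ne v}g_Z(u,v).
\]
With $N=2\sum_e\kappa(e)$, we have
\begin{equation}\label{eq:total}
\sum_{Z,u}g_Z^+(u)=\sum_{Z,v}g_Z^-(v)\le N.
\end{equation}
The total weights of oriented segments with two and with three edges are
\[
N_2=\sum_{a,b,c}m(a,b,c)=2(\Lambda-f),\qquad N_3=\sum_{a,b,c,d}m(a,b,c,d)=2(\Lambda-2f)>0.
\]

Draw $(Z,a,b,c,d)$ with probability $m_Z(a,b,c,d)/N_3$, and define six random variables:
\begin{align*}
R_1&=\frac{2\,g_Z(b,c)\,g_Z(b,d)}{g_Z^+(b)\,m_Z(b,c,d)},&
R_3&=\frac{g_Z^+(b)}{m_Z(b)},&
R_5&=\frac{\pi_{cd}(Z)}{\pi_{bd}(Z)},\\
R_2&=\frac{2\,g_Z(b,c)\,g_Z(a,c)}{g_Z^-(c)\,m_Z(a,b,c)},&
R_4&=\frac{g_Z^-(c)}{m_Z(c)},&
R_6&=\frac{\pi_{ab}(Z)}{\pi_{ac}(Z)}.
\end{align*}
Every factor here is positive on every outcome of positive probability.

\paragraph{The product is at least $4$.}
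Neither $b$ nor $c$ is an end of $Z$. Applying Lemma~\ref{lem:product}(a) at both vertices gives
\[
R_1R_2R_3R_4=4\left(\frac{g_Z(b,c)}{m_Z(b,c)}\right)^{2}\frac{g_Z(b,d)}{m_Z(c,d)}\cdot\frac{g_Z(a,c)}{m_Z(a,b)}.
\]
By Lemma~\ref{lem:product}(b), $m_Z(u,v)=m(uv)\,\pi_{uv}(Z)$ for each of the edges $ab$, $bc$ and $cd$. Therefore
\begin{equation}\label{eq:product}
\prod_{i=1}^6R_i=4\left(\frac{\kappa(bc)}{m(bc)}\right)^{2}\frac{\kappa(bd)}{m(cd)}\cdot\frac{\kappa(ac)}{m(ab)}\ \ge\ 4.
\end{equation}
The inequality holds because $\kappa\ge m$ on edges, $\kappa\ge1$ on the chords $ac$ and $bd$, and $m\le1$.

\paragraph{The expectations are small.}
Each partial outcome, such as $(Z,b,c,d)$, $(Z,a,b,c)$, $(Z,b)$ or $(Z,c)$, has probability at most its $m_Z$-value divided by $N_3$.

If $m_Z(b,c,d)>0$, then $b,c,d$ lie in this order on a shortest path, so $\dist_\lambda(b,c)<\dist_\lambda(b,d)$. For fixed $Z$ and $b$, it follows that $c\ne d$ and that at most one of $(c,d)$ and $(d,c)$ occurs. Hence
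\[
\sum_{c,d:\ m_Z(b,c,d)>0}2\,g_Z(b,c)\,g_Z(b,d)\le g_Z^+(b)^2.
\]
Together with \eqref{eq:total}, this gives $\E R_1\le N/N_3$. Similarly, $m_Z(a,b,c)>0$ implies $\dist_\lambda(b,c)<\dist_\lambda(a,c)$, which gives $\E R_2\le N/N_3$. The bounds $\E R_3\le N/N_3$ and $\E R_4\le N/N_3$ follow directly from \eqref{eq:total}.

By Lemma~\ref{lem:product}(b), $m_Z(b,c,d)=m(b,c,d)\,\pi_{bd}(Z)$. Thus
\[
\E R_5\le\frac1{N_3}\sum_{b,c,d}m(b,c,d)\sum_Z\pi_{cd}(Z)\le\frac{N_2}{N_3}.
\]
The identity $m_Z(a,b,c)=m(a,b,c)\,\pi_{ac}(Z)$ gives $\E R_6\le N_2/N_3$ in the same way.

\paragraph{Combining the bounds.}
By \eqref{eq:product} and Jensen's inequality,
\[
\ln4\le\sum_{i=1}^6\E\ln R_i\le\sum_{i=1}^6\ln\E R_i\le4\ln\frac N{N_3}+2\ln\frac{N_2}{N_3}.
\]
Using $z^{3/2}\ge(3z-1)/2$ for $z\ge0$, we conclude that
\[
N\ge\sqrt2\,N_2\Big(\frac{N_3}{N_2}\Big)^{3/2}\ge\sqrt2\cdot\frac{3N_3-N_2}{2}=\sqrt2\,(2\Lambda-5f).
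\]
Dividing by $2$ proves the lemma.
\end{proof}

\begin{corollary}\label{cor:load}
Let $D$, $x$ and $\mu$ be as in Theorem~\ref{thm:packing}. Put $f=\sum_P\mu(P)$ and $T=\sum_{e\in E}\load(e)$. Then
\[
|\supp(x)|\le T\qquad\text{and}\qquad\sqrt2\,\Big(T-\frac72f\Big)\le|D|+T.
\]
\end{corollary}
\begin{proof}
By complementary slackness, every edge of $\supp(x)$ has load $1$, which proves the first inequality. For the second, take $\kappa=1$ on $D$ and $\kappa=\load$ on $E$. Properties (P1)--(P3) supply the hypotheses of Lemma~\ref{lem:chord}. Moreover, $\sum_e\kappa(e)=|D|+T$ and $T=\Lambda+f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the loop of Algorithm~\ref{alg:main} runs $t$ times, so that $|D|\le3t$. Let $S^*$ be the set of pairs violated by an optimal solution. The $t$ triangles and conflicts chosen by the loop are pairwise edge-disjoint, and $S^*$ meets each of them. Hence $|S^*\cap D|\ge t$.

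Take $\mu$ from Theorem~\ref{thm:packing}. Every packed path forms a broken cycle inside $E$ together with its top, and $S^*$ meets that cycle. Hence
\[
f\le\sum_{e\in S^*\cap E}\load(e)\le|S^*\cap E|,
\]
and so $t+f\le\opt$.

Corollary~\ref{cor:load} gives $T\le(1+\sqrt2)|D|+\frac72(2+\sqrt2)f$. The cost of the output is therefore at most
\[
|S|\le|D|+T\le(2+\sqrt2)\Big(|D|+\frac72f\Big)\le(2+\sqrt2)\Big(3t+\frac72f\Big)\le\frac72(2+\sqrt2)\opt.
\]
All steps of the algorithm are deterministic and take polynomial time.
\end{proof}

\section{Construction of the Structured Packing}\label{sec:construction}

We now prove Theorem~\ref{thm:packing}. The optimal solutions of \eqref{eq:dual} form a nonempty compact polytope. Let $\mathcal M$ be the set of optimal solutions that minimize the total load
\[
\sum_{e\in E}\load(e)=\sum_P(|P|+1)\,\mu(P).
\]
Choose $\mu\in\mathcal M$ to maximize the entropy $-\sum_P\mu(P)\ln\mu(P)$, where $0\ln0=0$.

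\subsection{Shortest Paths}

\begin{lemma}
The solution $\mu$ satisfies \textup{(P1)}.
\end{lemma}
\begin{proof}
Let $P$ be packed, with top $st$. Complementary slackness gives
\[
x_{st}+\sum_{e\in P}x_e=\df(P),\qquad\text{that is,}\qquad\lambda(P)=w(st)-x_{st}.
\]
By feasibility of $x$, every path from $s$ to $t$ in $G$ has $\lambda$-length at least $w(st)-x_{st}$. So $P$ is a shortest path.

The first equation also shows that $\df(P)\ge0$. If $\df(P)=0$, setting $\mu(P)=0$ would preserve feasibility and optimality while decreasing the total load. Thus $P$ is broken. A path with one edge has deficit zero, and a broken path with two edges would give a broken triangle in $G$. Hence $|P|\ge3$.
\end{proof}

\subsection{Shortcuts}

\begin{lemma}
The solution $\mu$ satisfies \textup{(P2)}.
\end{lemma}
\begin{proof}
Let $a,b,c$ be consecutive on a packed path $P$, and suppose that $ac\in E$ and $\load(ac)<1$. Replace $ab,bc$ by $ac$ to obtain a path $P'\in\mathcal P$ with the same top. Since $G$ has no broken triangle, $w(ac)\le w(ab)+w(bc)$, and so $\df(P')\ge\df(P)$.

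Move a sufficiently small weight from $P$ to $P'$. Only the load of $ac$ increases, so the solution stays feasible. The objective does not decrease, and the total load decreases. This contradicts $\mu\in\mathcal M$.
\end{proof}

\subsection{Exchanges}

\begin{lemma}\label{lem:exchange}
The solution $\mu$ satisfies \textup{(P3)}.
\end{lemma}
\begin{proof}
Write $P=AIB$, $Q=A'I'B'$, $P'=AI'B$ and $Q'=A'IB'$. The identity is trivial if $I=I'$ or $(A,B)=(A',B')$, so assume that neither holds. It suffices to show that
\begin{equation}\label{eq:exchange}
\mu(P)\mu(Q)\le\mu(P')\mu(Q'),
\end{equation}
since interchanging $I$ and $I'$ then gives the reverse inequality. We may assume that $P$ and $Q$ are packed.

By (P1), $I$ and $I'$ are both shortest paths from $u$ to $v$. Hence $P'$ and $Q'$ are shortest walks. Since $\lambda>0$, they are paths. They have the same tops as $P$ and $Q$, respectively, so they belong to $\mathcal P$. The four oriented paths are distinct, and $u$ precedes $v$ on each of them. They are therefore distinct as undirected paths as well.

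Subtract a small $\varepsilon>0$ from $\mu(P)$ and $\mu(Q)$, and add it to $\mu(P')$ and $\mu(Q')$. The two pairs of paths use the same multiset of edges and the same multiset of tops. Thus all loads and the objective are unchanged, and the new solution lies in $\mathcal M$. The right derivative of the entropy at $\varepsilon=0$ is
\[
\ln\frac{\mu(P)\mu(Q)}{\mu(P')\mu(Q')},
\]
interpreted as $+\infty$ if the denominator vanishes. By the choice of $\mu$, this derivative is not positive, which proves \eqref{eq:exchange}.
\end{proof}

Theorem~\ref{thm:packing} follows from the three lemmas, and the proof of Theorem~\ref{thm:main} is complete.

\section{Extensions}

Throughout this section, $\phi\equiv\gamma$.

\subsection{Increase-Only Repair}

\begin{proof}[Proof of Theorem~\ref{thm:increase}]
An increase-only solution must change a light edge of every broken cycle. Conversely, suppose that $S$ contains a light edge of every broken cycle. Then every path that avoids $S$ weighs at least as much as its top. The metric in the proof of Proposition~\ref{prop:hit} therefore satisfies $\rho\ge w$, with equality outside $S$.

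We modify Algorithm~\ref{alg:main} in two places. First, while some broken triangle has both light edges outside $D$, add those two edges to $D$. After $t$ iterations, $|D|=2t$. Second, let $\mathcal P$ consist of all paths of $G$ with at least one edge, whether or not their tops lie in $E$, and use the constraints
\[
\sum_{e\in P}x_e\ge\df(P)\qquad\forall P\in\mathcal P.
\]
These say that $\dist_\lambda(s,t)\ge w(st)$ for all pairs, so the LP again has a compact formulation. The set $S=D\cup\supp(x)$ contains a light edge of every broken cycle.

In the dual, $\load(e)=\sum_{P\ni e}\mu(P)$, and the total load is $\Lambda$. The proofs in Section~\ref{sec:construction} apply with the term $x_{st}$ omitted. Indeed, both uses of the absence of broken triangles concern a triangle whose two light edges lie in $E$, and no such triangle remains. So (P1)--(P3) hold. Complementary slackness and Lemma~\ref{lem:chord}, with $\kappa=1$ on $D$ and $\kappa=\load$ on $E$, give
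\[
|\supp(x)|\le\Lambda,\qquad\sqrt2\,\Big(\Lambda-\frac52f\Big)\le|D|+\Lambda.
\]
An optimal solution changes at least $t$ pairs of $D$. It also changes an edge of every packed path, and hence at least $f$ pairs of $E$. Therefore
\[
|S|\le|D|+\Lambda\le(2+\sqrt2)\Big(2t+\frac52f\Big)\le\frac52(2+\sqrt2)\opt.\qedhere
\]
\end{proof}

\subsection{Packing Broken Triangles}

In the proof of Theorem~\ref{thm:main} we bounded $f$ by $\opt$. To bound $\opt$ by the number of triangles, we first remove the broken cycles of bounded length, one length at a time.

\begin{lemma}\label{lem:step}
Let $k\ge4$, and suppose that $G=(V,\binom V2\setminus D)$ has no broken cycle with fewer than $k$ edges. Then some set of at most $2k|D|$ edges meets every broken cycle of $G$ with $k$ edges.
\end{lemma}
\begin{proof}
Use \eqref{eq:primal} and its dual with a different family in place of $\mathcal P$: the oriented walks $X=(X_0,\dots,X_{k-1})$ in $G$ with $X_0X_{k-1}\in E$. Edges are counted with multiplicity in deficits, constraints and loads. Let $x$ be an optimal primal solution. Among the optimal dual solutions, choose $\mu$ with minimum total weight $f$ and, subject to this, with maximum entropy.

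The support of $x$ meets every broken cycle with $k$ edges. Its size is at most the total load $kf$. It remains to prove $f\le2|D|$, and we may assume $f>0$.

As in Section~\ref{sec:construction}, each packed walk has positive deficit. No shorter walk with the same ends has positive deficit, since it would contain a broken path with fewer than $k-1$ edges. For $i\in\{0,1\}$, it follows that $X_i\ne X_{i+2}$. It also follows that $X_iX_{i+2}\in D$, because otherwise this edge would be a shortcut that does not decrease the deficit.

Draw $X$ from $\mu/f$, and write $(a,b,c,d)=(X_0,X_1,X_2,X_3)$. Two walks that agree in positions $i$ and $i+2$ can exchange their vertices in position $i+1$. This preserves all loads, the objective and $f$. The entropy argument of Lemma~\ref{lem:exchange} therefore shows that $b$ and $d$ are independent given $(a,c)$, and that $a$ and $c$ are independent given $(b,d)$.

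Let $H$ denote Shannon entropy with natural logarithms, and put $h=H(a,b,c,d)$. These independences give
\begin{align*}
h&=H(a,c)+H(b\mid a,c)+H(d\mid a,c),\\
h&=H(b,d)+H(a\mid b,d)+H(c\mid b,d).
\end{align*}
Since conditioning does not increase entropy, they also give
\begin{align*}
h&\ge H(a,b)+H(c\mid a,b,d)+H(d\mid a,b,c)=H(a,b)+H(c\mid b,d)+H(d\mid a,c),\\
h&\ge H(c,d)+H(a\mid b,c,d)+H(b\mid a,c,d)=H(c,d)+H(a\mid b,d)+H(b\mid a,c).
\end{align*}
Comparing the two sums, we obtain
\[
H(a,c)+H(b,d)\ge H(a,b)+H(c,d).
\]
Each value of $(a,b)$ or $(c,d)$ has probability at most $1/f$, because loads are at most $1$. So the right side is at least $2\ln f$. Each of $(a,c)$ and $(b,d)$ takes at most $2|D|$ values, so the left side is at most $2\ln(2|D|)$. Hence $f\le2|D|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangles}]
Start with the $3t$ edges of a maximal family of $t$ edge-disjoint broken triangles. Apply Lemma~\ref{lem:step} for $k=4,\dots,12$ in turn, each time adding the new edges to $D$. The resulting set meets every broken cycle with at most $12$ edges and satisfies
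\[
|D|\le3t\prod_{k=4}^{12}(2k+1).
\]
Now apply Corollary~\ref{cor:load} to this set $D$. Every packed path has at least $12$ edges, so $f\le T/13$. Hence
\[
\Big(\frac{19\sqrt2}{26}-1\Big)T\le|D|,
\]
which gives $T\le30|D|$. The set $D\cup\supp(x)$ meets every broken cycle, so Proposition~\ref{prop:hit} yields $\opt\le31|D|$. The theorem holds with $K=93\prod_{k=4}^{12}(2k+1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHL02}
N.~Alon, S.~Hoory, and N.~Linial.
The Moore bound for irregular graphs.
\emph{Graphs and Combinatorics}, 18:53--57, 2002.

\bibitem{BBC04}
N.~Bansal, A.~Blum, and S.~Chawla.
Correlation clustering.
\emph{Machine Learning}, 56:89--113, 2004.

\bibitem{BGGTU15}
F.~Bonchi, A.~Gionis, F.~Gullo, C.~E. Tsourakakis, and A.~Ukkonen.
Chromatic correlation clustering.
\emph{ACM Transactions on Knowledge Discovery from Data}, 9(4), 2015.

\bibitem{BDST08}
J.~Brickell, I.~S. Dhillon, S.~Sra, and J.~A. Tropp.
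The metric nearness problem.
\emph{SIAM Journal on Matrix Analysis and Applications}, 30(1):375--396, 2008.

\bibitem{CCLLNV24}
N.~Cao, V.~Cohen-Addad, E.~Lee, S.~Li, A.~Newman, and L.~Vogl.
Understanding the cluster linear program for correlation clustering.
In \emph{STOC}, 2024.

\bibitem{CG24}
M.~Charikar and R.~Gao.
Improved approximations for ultrametric violation distance.
In \emph{SODA}, 2024.

\bibitem{CFLM22}
V.~Cohen-Addad, C.~Fan, E.~Lee, and A.~de~Mesmay.
Fitting metrics and ultrametrics with minimum disagreements.
In \emph{FOCS}, 2022.

\bibitem{CE06}
D.~Coppersmith and M.~Elkin.
Sparse sourcewise and pairwise distance preservers.
\emph{SIAM Journal on Discrete Mathematics}, 20(2):463--501, 2006.

\bibitem{FGRSV20}
C.~Fan, A.~C. Gilbert, B.~Raichel, R.~Sonthalia, and G.~Van~Buskirk.
Generalized metric repair on graphs.
In \emph{SWAT}, 2020.

\bibitem{FRV18}
C.~Fan, B.~Raichel, and G.~Van~Buskirk.
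Metric violation distance: Hardness and approximation.
In \emph{SODA}, 2018.

\bibitem{GS26}
D.~Garc\'ia-Soriano and A.~Schohn.
Approximate dual separation for the cluster LP: A 1.387-approximation for correlation clustering.
arXiv:2607.27829, 2026.

\bibitem{GJ17}
A.~C. Gilbert and L.~Jain.
If it ain't broke, don't fix it: Sparse metric repair.
In \emph{Allerton Conference on Communication, Control, and Computing}, 2017.

\bibitem{KR08}
S.~Khot and O.~Regev.
Vertex cover might be hard to approximate to within $2-\varepsilon$.
\emph{Journal of Computer and System Sciences}, 74(3):335--349, 2008.

\bibitem{LFL25}
D.~Lee, C.~Fan, and E.~Lee.
1.64-approximation for chromatic correlation clustering via chromatic cluster LP.
arXiv:2507.15417, 2025.

\end{thebibliography}
\end{document}
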